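\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\bar\partial}
\numberwithin{equation}{section}

\begin{document}
\title[]{On Serrin's overdetermined problem for polyharmonic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Serrin's symmetry theorem for the clamped polyharmonic torsion
problem of every order in two-dimensional space forms, by means of a
P-function. The same function shows that balls maximize the torsional rigidity
of $(-\Delta)^m$ among open subsets of $\R^n$ of given volume, for every $m$ if
$n=2$ and for $m\le n$ in general.
\end{abstract}

\maketitle

\section{Introduction}
A celebrated theorem of Serrin \cite{Se} states that balls are the only smooth
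bounded domains of $\R^n$ whose torsion function has constant normal
derivative. This is the case $m=1$ of the following question. If the solution to
\begin{equation}\label{eucl}
(-\Delta)^m v=1\ \text{ in }\Omega,\qquad
v=|\nabla v|=\dots=|\nabla^{m-1}v|=0\ \text{ on }\partial\Omega
\end{equation}
is such that $|\nabla^m v|$ is constant on $\partial\Omega$, must $\Omega$ be a
ball?

For $m=1$, Weinberger \cite{We} replaced Serrin's moving planes by a
subharmonic P-function and the Poho\v{z}aev identity. In 1986 Bennett \cite{Be}
answered the question for $m=2$ along the same lines, and further proofs are in
\cite{PS,Da}. To our knowledge the question has remained open for every
$m\ge3$, even in the plane. The difficulty is that \eqref{eucl} has no maximum
principle in a general domain (see \cite{GGS}). For $m=2$ the extra condition
prescribes $\Delta v$ on the boundary, so that the problem splits into second
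order Dirichlet problems. For $m\ge3$ it does not prescribe $\Delta^{m-1}v$.

In space forms, Serrin's theorem is due to Molzon \cite{Mol} and to Kumaresan
and Prajapat \cite{KP}. Ciraolo and Vezzoni \cite{CV} showed that Weinberger's
argument also survives in curvature $K$. Their idea is to use the operator
$\Delta+nK$, for which the radial solution has Hessian proportional to the
metric, and to integrate the P-function against the divergence of a conformal
vector field. Later developments such as \cite{FR,GJY,AC} also concern second
order equations.

In this paper we carry that idea to every order, and we answer the question
above in dimension two. Let $(M,g)$ be one of the following surfaces of constant
curvature $K$, where $g=dr^2+h(r)^2d\theta^2$:
\begin{enumerate}
\item[-] the Euclidean plane, with $K=0$ and $h(r)=r$;
\item[-] the hyperbolic plane, with $K=-1$ and $h(r)=\sinh r$;
\item[-] the open hemisphere, with $K=1$, $h(r)=\sin r$ and $r<\pi/2$.
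\end{enumerate}
For an integer $m\ge1$ we consider the operator
$$
L_m=\prod_{k=1}^m\bigl(-\Delta-k(k+1)K\bigr).
$$
It equals $(-\Delta)^m$ when $K=0$, and $L_1v=1$ is the equation of \cite{CV}.
We prove the following theorem, in which nothing is assumed on the topology of
$\Omega$ or on the sign of $v$.

\begin{theorem}\label{main}
Let $m\ge1$ and let $\Omega$ be a relatively compact connected open subset of
$M$ with $C^1$ boundary. Suppose that $v\in C^{2m}(\overline\Omega)$ solves
\begin{equation}\label{pb}
\begin{cases}
L_mv=1&\text{in }\Omega,\\
v=|\nabla v|=\dots=|\nabla^{m-1}v|=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
and that, for some constant $c$,
\begin{equation}\label{over}
|\nabla^mv|=c\quad\text{on }\partial\Omega .
\end{equation}
Then $\Omega$ is a geodesic disc $B_R$ and $v$ is radial about its center.
\end{theorem}

Conversely, let $H(r)=\int_0^rh$. In the disc $\{r<R\}$ the problem is solved by
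$$
v=\frac{2\,\bigl(H(R)-H(r)\bigr)^m}
{(m!)^2\bigl[(\dot h(R)+1)^{m+1}-(\dot h(R)-1)^{m+1}\bigr]}\,.
$$
For $K\ne0$ one checks this by expanding $v$ in Legendre polynomials of
$\dot h(r)$, since $L_m$ annihilates those of degrees $1,\dots,m$.

To define the P-function we use a stereographic coordinate $z$, with $|z|<2$
if $K\neq0$, in which
$$
g=\sigma^{-2}|dz|^2,\qquad \sigma=1+\tfrac K4|z|^2,\qquad
\dot h=\sigma^{-1}\bigl(1-\tfrac K4|z|^2\bigr)>0 .
$$
We write $\partial=\partial/\partial z$ and $\db=\partial/\partial\bar z$, and
we set
\begin{equation}\label{P}
P(v)=\frac{4^m}{m+1}\sum_{j,k=0}^m(-1)^{m+j+k}\,
\partial^j\db^kU\;\partial^{m-j}\db^{m-k}U,\qquad U=\sigma^mv .
\end{equation}
This function is real. For $m=1$ it is Miranda's expression
$|\nabla U|^2-U\Delta U$ in the flat metric \cite{Mi}, and on solutions it equals
the P-function $|\nabla v|^2+v+Kv^2$ of \cite{CV}. For $m=2$ and $K=0$ it is a
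multiple of Bennett's function. The role of the traceless Hessian is now played
by $\partial^{m+1}U$.

Condition \eqref{over} comes from shape optimization. For an open set
$\Omega\subset\R^n$ of finite measure, let
$$
T_m(\Omega)=\sup_{0\ne u\in C_c^\infty(\Omega)}
\frac{\bigl(\int u\bigr)^2}{\int|\nabla^mu|^2}\,.
$$
Then $T_m(\Omega)=\int_\Omega v$, where $v\in H^m_0(\Omega)$ solves
\eqref{eucl}, and \eqref{over} says that $\Omega$ is critical for $T_m$ at fixed
volume. That balls maximize $T_1$ is Saint-Venant's conjecture, proved by
P\'olya \cite{Po}. The result for $T_2$ was obtained recently by Ashbaugh,
Bucur, Laugesen and Leylekian \cite{ABLL}. Both proofs use symmetrization, and
we know of no such result for $m\ge3$. The P-function \eqref{P} gives the
following one.

\begin{theorem}\label{SV}
Assume that either $n=2$ and $m\ge1$, or $2\le m\le n$. If $\Omega\subset\R^n$
is an open set of finite measure and $B$ is a ball with $|B|=|\Omega|$, then
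$$
T_m(\Omega)\le T_m(B).
$$
Among bounded open sets with $C^\infty$ boundary, only balls give equality.
\end{theorem}

In particular, the inequality for $m=3$ holds in every dimension $n\geq2$. In
the plane the theorem reads
\begin{equation}\label{planar}
T_m(\Omega)\le\frac{|\Omega|^{m+1}}{(4\pi)^m\,m!\,(m+1)!}\,,
\end{equation}
and we prove it by following $T_m$ along a Hele-Shaw flow. We do not settle the
overdetermined problem when $n\ge3$ and $m\ge3$, nor the inequality when
$3\le n<m$.

\medskip
In what follows $\nabla^k$ denotes the tensor of $k$-th derivatives and $\nu$
the outer unit normal. By a \emph{smooth set} we mean a nonempty bounded open
set with $C^\infty$ boundary.

\section{Proof of the symmetry result}

Throughout this section we put
$$
\delta=\sigma^2\db,\qquad e=\sigma^{-m}\partial^{m+1}U,\qquad
\kappa=\frac{4^m}{m+1},
$$
so that $\Delta=4\delta\partial$. We begin with the subharmonicity of $P=P(v)$.
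Solutions of $L_mv=1$ are smooth in the interior by ellipticity.

\begin{lemma}\label{sub}
If $L_mv=1$ in an open subset of $M$, then $\delta^me=0$,
\begin{equation}\label{dP}
\partial P=2\kappa\sum_{j=0}^{m-1}(-1)^j\,\delta^je\;\delta^{m-j}v,
\end{equation}
and
\begin{equation}\label{DP}
\Delta P=8\kappa\,\sigma^2\,|\partial^{m+1}U|^2\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
We use Bol's identity \cite{Bol},
\begin{equation}\label{bol}
\delta^kf=\sigma^{k+1}\db^k(\sigma^{k-1}f).
\end{equation}
It follows by induction on $k$, because $\db^2\sigma=0$ gives
$\sigma^{k+2}\db^{k+1}(\sigma \phi)=\delta(\sigma^{k+1}\db^k\phi)$ for every
smooth $\phi$.

\emph{Step 1.} For a smooth function $u$ let
$E_k[u]=\sigma^{-2k}(\sigma^2\partial)^ku$. The conjugate of \eqref{bol} shows
that $e=E_{m+1}[v]$. Moreover $E_{k+1}=D_kE_k$, where
$D_k=\partial+2k\,(\partial\log\sigma)$. Since
$\sigma^2\partial\db\log\sigma=K/4$, we have
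$$
4\delta D_k=4D_{k-1}\delta+2kK .
$$
Starting from $4\delta E_1[u]=\Delta u$, we obtain by induction
$$
4\delta E_{k+1}[u]=E_k\bigl[(\Delta+k(k+1)K)u\bigr].
$$
Hence $(4\delta)^me=(-1)^m\partial(L_mv)=0$.

\emph{Step 2.} Consider the classical bilinear concomitant
$$
[f,\phi]=\sum_{k=0}^m(-1)^k\,\db^kf\;\db^{m-k}\phi=(-1)^m[\phi,f].
$$
Its derivative telescopes:
$\db[f,\phi]=f\,\db^{m+1}\phi+(-1)^m\phi\,\db^{m+1}f$. We claim that
\begin{equation}\label{cov}
[\sigma^mf,\sigma^m\phi]=\sum_{j=0}^m(-1)^j\,\delta^jf\;\delta^{m-j}\phi .
\end{equation}
By \eqref{bol}, applying $\delta$ to either side gives
$f\,\delta^{m+1}\phi+(-1)^m\phi\,\delta^{m+1}f$. The difference of the two
sides is thus holomorphic, and so it vanishes if $f$ has compact support. As
\eqref{cov} is a local statement, it holds in general.

\emph{Step 3.} By definition,
$P=\kappa\sum_{j=0}^m(-1)^{m+j}[\partial^jU,\partial^{m-j}U]$. This sum
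telescopes under $\partial$, and we find
$$
\partial P=\kappa(-1)^m[U,\partial^{m+1}U]+\kappa[\partial^{m+1}U,U]
=2\kappa\,[\sigma^me,\sigma^mv].
$$
Now \eqref{dP} follows from \eqref{cov} and Step 1. Applying $4\delta$ to
\eqref{dP} and using $\delta^me=0$ again, we get
$\Delta P=8\kappa\,e\,\delta^{m+1}v$. Since
$\delta^{m+1}v=\sigma^{m+2}\db^{m+1}U$ and $U$ is real, this is \eqref{DP}.
\end{proof}

The maximum principle then gives the following alternative.

\begin{corollary}\label{alt}
If $v\in C^{2m}(\overline\Omega)$ solves \eqref{pb}, then
\begin{equation}\label{bdry}
P=|\nabla^mv|^2\quad\text{on }\partial\Omega .
\end{equation}
Under the assumptions of Theorem \ref{main}, either $P\equiv c^2$ in $\Omega$ or
\begin{equation}\label{strict}
\int_\Omega\dot h\,P<c^2\int_\Omega\dot h .
\end{equation}
\end{corollary}

\begin{proof}
All derivatives of $U$ of order less than $m$ vanish on $\partial\Omega$. Hence
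only the terms with $j+k=m$ survive in \eqref{P}, and
$P=\kappa\sum_{j=0}^m|\partial^j\db^{m-j}U|^2$ there. The symmetric tensor of
$m$-th Euclidean derivatives of $U$ vanishes when one of its arguments is
tangent to $\partial\Omega$. It therefore equals $aN^{\otimes m}$, where $N$ is
the Euclidean unit normal. Since $U=\sigma^mv$ and $g=\sigma^{-2}|dz|^2$, we have
$|a|=|\nabla^mv|$. Thus each of the $m+1$ squares equals $4^{-m}|\nabla^mv|^2$,
which proves \eqref{bdry}.

If \eqref{over} holds, Lemma \ref{sub} and the strong maximum principle show
that either $P\equiv c^2$ or $P<c^2$ in $\Omega$. In the second case
\eqref{strict} holds because $\dot h>0$.
\end{proof}

The second possibility is ruled out by an identity of Poho\v{z}aev type for the
conformal field $h\partial_r=z\partial+\bar z\db$.

\begin{lemma}\label{poho}
Under the assumptions of Theorem \ref{main},
$$
\int_\Omega\dot h\,P=c^2\int_\Omega\dot h .
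$$
\end{lemma}

\begin{proof}
Let
$$
Q=\sum_{j=0}^{m-1}(-1)^j(j+1)\,\delta^je\;\delta^{m-1-j}v .
$$
This function involves derivatives of $v$ of order at most $2m$, so it is
continuous on $\overline\Omega$. It vanishes on $\partial\Omega$, because the
last factor of each term does. From $\delta^me=0$ and \eqref{dP} we obtain
$\partial P=2\kappa\,\delta Q$. Since
$\partial(z\sigma^{-2})=\dot h\,\sigma^{-2}$, it follows that
$$
\dot h\,(P-c^2)\,\sigma^{-2}
=\partial\bigl(z\sigma^{-2}(P-c^2)\bigr)-2\kappa\,\db(zQ).
$$
We integrate with respect to Lebesgue measure, recalling that $\sigma^{-2}$ is
the area density of $g$. Both $P-c^2$ and $Q$ vanish on $\partial\Omega$, so the
right-hand side has integral zero by the divergence theorem.
\end{proof}

It remains to discuss equality in \eqref{DP}. The next lemma takes the place of
the Obata-type argument of \cite{CV}.

\begin{lemma}\label{obata}
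Let $\Omega\subset\mathbb C$ be a bounded connected open set. Let
$U\not\equiv0$ be a real function in
$C^\infty(\Omega)\cap C^{m-1}(\overline\Omega)$ whose derivatives of orders
$0,\dots,m-1$ vanish on $\partial\Omega$. If $\partial^{m+1}U=0$ in $\Omega$,
then $\Omega$ is a disc $\{|z-z_0|<\rho\}$ and $U$ is a multiple of
$(\rho^2-|z-z_0|^2)^m$.
\end{lemma}

\begin{proof}
As $U$ is real, we also have $\db^{m+1}U=0$. Hence $U=F(z,\bar z)$ for a nonzero
polynomial $F\in\mathbb C[z,w]$ of degree at most $m$ in each variable. This
polynomial vanishes to order at least $m$ on the infinite set
$S=\{(z,\bar z):z\in\partial\Omega\}$.

Let $q$ be an irreducible factor of $F$ which vanishes at infinitely many points
of $S$. It must depend on both variables. By B\'ezout's theorem, at all but
finitely many of these points $dq\ne0$ and no other irreducible factor vanishes.
Therefore $q^m$ divides $F$. Comparing degrees, we see that $F$ is a constant
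multiple of $q^m$ and that $q$ has degree one in each variable.

The real and imaginary parts of $q(z,\bar z)$ are then of the form
$\alpha|z|^2+\operatorname{Re}(\beta z)+\gamma$, and they vanish on
$\partial\Omega$. So $\partial\Omega$ lies in a circle or a line, and the bounded
open set $\Omega$ must be a disc $\{|z-z_0|<\rho\}$. Both parts vanish on its
boundary, so both are multiples of $\rho^2-|z-z_0|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{alt} and Lemma \ref{poho}, $P$ is constant. Then
$\partial^{m+1}U=0$ by Lemma \ref{sub}, and $U\not\equiv0$ because $L_mv=1$. By
Lemma \ref{obata}, $\Omega$ is a disc in the coordinate $z$, and hence a geodesic
disc. We move its center to the origin by an isometry of the space form and
apply the argument again. We find that $v$ is a multiple of
$\sigma^{-m}(\rho^2-|z|^2)^m$, which is radial.
\end{proof}

\section{Proof of the Saint-Venant inequality}

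From now on $K=0$. On a smooth set $\Omega$ we denote by $v$ the solution to
\eqref{eucl}, and by $\tau$ the solution to $-\Delta\tau=1$ with $\tau=0$ on
$\partial\Omega$. Both belong to $C^\infty(\overline\Omega)$. We first integrate
$\Delta P$ against $\tau$, a device which goes back to \cite{PS}.

\begin{lemma}\label{ineq}
For every smooth set $\Omega\subset\R^2$,
$$
\int_{\partial\Omega}|\nabla^mv|^2\,|\nabla\tau|\ge(m+1)\,T_m(\Omega).
$$
If equality holds, then every component of $\Omega$ is a disc.
\end{lemma}

\begin{proof}
We integrate each of the $(m+1)^2$ terms of \eqref{P} by parts, moving all
derivatives to the second factor. Each boundary term is a product of two
derivatives of $v$ whose orders add up to $2m-1$, so it vanishes. Hence
$$
\int_\Omega P=(m+1)\int_\Omega v\,(-\Delta)^mv=(m+1)\,T_m(\Omega).
$$
Green's formula and \eqref{bdry} now give
$$
\int_{\partial\Omega}|\nabla^mv|^2|\nabla\tau|-(m+1)\,T_m(\Omega)
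=\int_\Omega\tau\,\Delta P .
$$
Since $\tau>0$ in $\Omega$, we conclude by Lemmas \ref{sub} and \ref{obata}.
\end{proof}

The boundary integral above is a shape derivative. We need only one half of
Hadamard's formula, and we recall its proof.

\begin{lemma}\label{had}
If $\Omega$ is a smooth set and $Y$ is a smooth vector field with compact
support, then, as $t\to0$,
$$
T_m\bigl((\mathrm{id}+tY)(\Omega)\bigr)\ge T_m(\Omega)
+t\int_{\partial\Omega}|\nabla^mv|^2\,Y\cdot\nu+o(t).
$$
\end{lemma}

\begin{proof}
The number $T_m$ is the maximum of $2\int u-\int|\nabla^mu|^2$ over $H_0^m$. We
take $u=v\circ(\mathrm{id}+tY)^{-1}$. With $v'=-Y\cdot\nabla v$, the derivative
of this functional at $t=0$ is
$$
2\int_\Omega v'-2\int_\Omega\nabla^mv\cdot\nabla^mv'
-\int_{\partial\Omega}|\nabla^mv|^2\,Y\cdot\nu .
$$
On $\partial\Omega$ we have $\nabla^mv=a\,\nu^{\otimes m}$ and
$\nabla^{m-1}v'=-a\,(Y\cdot\nu)\,\nu^{\otimes(m-1)}$, while the lower derivatives
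of $v'$ vanish. Integrating by parts $m$ times, we get
$$
\int_\Omega\nabla^mv\cdot\nabla^mv'
=\int_\Omega v'-\int_{\partial\Omega}|\nabla^mv|^2\,Y\cdot\nu,
$$
and the lemma follows.
\end{proof}

We are thus led to move the boundary with speed $|\nabla\tau|$, which is a
Hele-Shaw flow. Since singularities may occur, we use the well-known weak
formulation by an obstacle problem (see \cite{Sa}), together with the following
theorem on generic regularity. It is the planar case of \cite[Theorem 1.1]{FRS};
see also the earlier work of Monneau \cite{Mon}.

\begin{quote}
(GR) Let $D$ be a disc. Let $w_s\ge0$ solve $\Delta w_s=\chi_{\{w_s>0\}}$ in $D$
for $s$ in an interval, with $w_s(x)$ continuous in $(x,s)$ for
$x\in\overline D$ and nondecreasing in $s$. Assume that for each $s$ and each
compact set $C\subset\partial D\cap\{w_s>0\}$ there is $\gamma>0$ such that
$w_{s'}-w_s\ge\gamma(s'-s)$ on $C$ for $s'>s$. Then, for almost every $s$, every
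free boundary point in $D$ is regular: near it, $\{w_s>0\}$ is one side of a
$C^\infty$ curve.
\end{quote}

Below, $B_r$ is the Euclidean disc of radius $r$ centered at the origin.

\begin{lemma}\label{flow}
Let $\Omega\subset B_\rho\subset\R^2$ be a smooth set. There is a nondecreasing
family of open sets $\Omega_s\supset\overline\Omega$, $s>1$, with the following
properties.
\begin{enumerate}
\item[(i)] $\Omega_s\subset B_{(\sqrt R+\sqrt\rho)^2}$, where $\pi R^2=s|\Omega|$.
\item[(ii)] $\Omega_s$ is a smooth set for almost every $s$.
\item[(iii)] Let $\Omega_s$ be smooth, with torsion function $\tau$, and let
$0<\eta<\frac12$. If $Y$ is a smooth compactly supported vector field with
$Y=(1-2\eta)|\nabla\tau|\,\nu$ on $\partial\Omega_s$, then
$(\mathrm{id}+tY)(\Omega_s)\subset\Omega_{(1+t)s}$ for all small $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a large disc $B_L$, let $w_s$ be the solution with zero boundary values of
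the obstacle problem
$$
w_s\ge0,\qquad\Delta w_s\le1-s\chi_\Omega,\qquad
\Delta w_s=1-s\chi_\Omega\ \text{ in }\Omega_s:=\{w_s>0\}.
$$
It is standard \cite[Chapter 1]{Fr} that $w_s\in W^{2,p}(B_L)$ for all
$p<\infty$, and that $w_s\le\Phi$ for every supersolution, that is, for every
nonnegative $\Phi\in H^1(B_L)$ with $\Delta\Phi\le1-s\chi_\Omega$. We extend
$w_s$ by zero. In $\Omega$ the function $w_s$ is strictly superharmonic, and its
gradient vanishes at its zeros in $B_L$. So $w_s>0$ on $\overline\Omega$, by the
strong maximum principle and Hopf's lemma. Consequently
$\Delta w_s=\chi_{\Omega_s}-s\chi_\Omega$ in $B_L$.

(i) Let $\Gamma(x)=-\frac1{2\pi}\log|x|$ and $V=\Gamma*\chi_{B_R}$. Then
$|\nabla V|\le R/2$ and $V\le\pi R^2\Gamma$, with equality in the latter outside
$B_R$. Therefore the function
$$
\Phi(x)=\frac{1}{|\Omega|}\int_\Omega\pi R^2\,\Gamma(x-y)\,dy-V(x)+\frac{\rho R}2
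$$
is nonnegative, and $\Phi(x)\le\rho R$ for $|x|\ge R+\rho$. Since
$\Delta\Phi=\chi_{B_R}-s\chi_\Omega$, we have $w_s\le\Phi$.

Let $x\in\Omega_s$ with $|x|=R+\rho+\ell$ and $\ell>0$. The function
$w_s(y)-|y-x|^2/4$ is harmonic in $\Omega_s\cap\{|y-x|<\ell\}$, positive at $x$
and negative on $\partial\Omega_s$. So it is positive at some point with
$|y-x|=\ell$, which gives $\ell^2/4<\rho R$. This proves (i). It also shows that
$w_s$ does not depend on $L$ when $L$ is large.

(ii) For $s'>s$, comparison with supersolutions gives
$$
\frac{s'}{s}\,w_s\le w_{s'}\le w_s+(s'-s)\,\frac{L^2-|x|^2}4\quad\text{in }B_L .
$$
Hence the sets $\Omega_s$ are nested, and (GR) applies in every disc whose
closure does not meet $\overline\Omega$. Countably many such discs cover
$\R^2\setminus\overline\Omega$, which contains every $\partial\Omega_s$.

(iii) Put $D=\Omega_s$ and $b=|\nabla\tau|$, so that $b>0$ on $\partial D$. The
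function $W=w_{(1+t)s}-(1+t)w_s$ satisfies
$$
\Delta W\le1-(1+t)\chi_D,\qquad W=w_{(1+t)s}\ge0\ \text{ outside }D .
$$
Let $\psi$ be harmonic in $D$ with $\psi=(1-\eta)b^2/2$ on $\partial D$. We
extend $\tau$ and $\psi$ smoothly across $\partial D$ and set
$$
Z=t\tau+t^2\psi+\frac{1+\eta}2\operatorname{dist}(\cdot,D)^2 ,
$$
which is of class $C^{1,1}$ near $\overline D$. For $p\in\partial D$ and
$0\le\theta\le1$, let $p_\theta=p+t\theta\,b(p)\nu(p)$. Then, uniformly in $p$
and $\theta$,
\begin{equation}\label{Z}
Z(p_\theta)=\frac{t^2b(p)^2}2\,(1-\theta)\bigl(1-\eta-(1+\eta)\theta\bigr)+O(t^3).
\end{equation}
Let $D'$ be the union of $D$ and the points $p_\theta$ with
$\theta<1/(1+\eta)$, and let $t$ be small. We have $\Delta Z=-t$ in $D$ and
$\Delta Z=1+\eta+O(t)\ge1$ in $D'\setminus\overline D$, so $W-Z$ is superharmonic
in $D'$. By \eqref{Z}, $Z<0\le W$ on $\partial D'$. Hence $W\ge Z$ in $D'$. Using
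\eqref{Z} again, we get $w_{(1+t)s}(p_\theta)>0$ for $0\le\theta\le1-2\eta$.
Together with $D\subset\Omega_{(1+t)s}$, this proves (iii).
\end{proof}

To reach higher dimensions we average over planar sections, much as Owen
\cite{Ow} averaged over lines to prove Hardy--Rellich inequalities. Let $d\Pi$
be the invariant measure on the affine $2$-planes of $\R^n$, normalized so that
$\int\bigl(\int_\Pi f\bigr)d\Pi=\int_{\R^n}f$. The next inequality is due to
Schneider \cite{Sc} for convex bodies (see \cite{Ga} for Borel sets). We include
a proof for completeness.

\begin{lemma}\label{sec}
Let $n\ge3$ and $2\le m\le n$. If $\Omega\subset\R^n$ is a bounded Borel set and
$B$ is a ball of the same volume, then
$$
\int|\Omega\cap\Pi|^{m+1}\,d\Pi\le\int|B\cap\Pi|^{m+1}\,d\Pi .
$$
\end{lemma}

\begin{proof}
For $x_0,x_1,x_2\in\R^n$ let $A=|(x_1-x_0)\wedge(x_2-x_0)|$. By the
Blaschke--Petkantschin formula, Lebesgue measure on $(\R^n)^3$ is a constant
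multiple of $A^{n-2}dx_0\,dx_1\,dx_2\,d\Pi$, where now the $x_i$ range over $\Pi$.
We parametrize $m-2$ further points of $\Pi$ by
$x_i=x_0+a_i(x_1-x_0)+b_i(x_2-x_0)$, $3\le i\le m$, each with Jacobian $A$. Up
to a constant, the left-hand side then equals
$$
\int_{\R^{2(m-2)}}\int_{(\R^n)^3}A^{m-n}\prod_{i=0}^m\chi_\Omega(x_i)\,
dx_0\,dx_1\,dx_2\;da\,db .
$$
Write $x_i=(y_i,t_i)\in\R^{n-1}\times\R$ and fix $a,b,y_0,y_1,y_2$. Each $t_i$ is
a linear function of $(t_0,t_1,t_2)$, and $A$ is an even convex function of these
variables. Since $m\le n$, the weight $A^{m-n}$ is a superposition of
characteristic functions of closed symmetric convex sets. Each such set is a
countable intersection of symmetric slabs.

The rearrangement inequality of \cite{BLL} states that the integral of a product
of nonnegative functions of linear forms does not decrease when each function is
replaced by its symmetric decreasing rearrangement. So Steiner symmetrization of
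$\Omega$ does not decrease our integral. A suitable sequence of Steiner
symmetrizations converges in measure to a ball, while staying in a fixed ball
\cite{BLL}. On subsets of a fixed ball the functional is continuous under
convergence in measure, by the normalization of $d\Pi$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SV}]
The functional $T_m$ is monotone under inclusion, additive on disjoint unions,
and homogeneous of degree $n+2m$ under dilations. Every test function is
supported in a smooth subset of $\Omega$, so we may assume that $\Omega$ is a
smooth set.

Let $n=2$ and put $T(s)=T_m(\Omega_s)$, with $\Omega_s$ as in Lemma \ref{flow}.
This function is nondecreasing. For almost every $s$ it is differentiable and
$\Omega_s$ is smooth. For such $s$, Lemmas \ref{flow}(iii), \ref{had} and
\ref{ineq} give, after letting $\eta\to0$,
$$
s\,T'(s)\ge(m+1)\,T(s).
$$
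The increment of the nondecreasing function $\log T$ is at least the integral of
its derivative. Since $T(s)\ge T_m(\Omega)$ for all $s>1$, we obtain
$T(s)\ge s^{m+1}T_m(\Omega)$. On the other hand, Lemma \ref{flow}(i) and scaling
give
$$
T(s)\le\bigl(1+\sqrt{\rho/R}\,\bigr)^{4(m+1)}s^{m+1}\,T_m(B).
$$
Letting $s\to\infty$, we conclude that $T_m(\Omega)\le T_m(B)$. In the disc $B_r$
we have $v=4^{-m}(m!)^{-2}(r^2-|x|^2)^m$, which gives the constant in
\eqref{planar}.

If equality holds, then $\Omega$ maximizes $T_m/|\cdot|^{m+1}$. We apply Lemma
\ref{had} with $Y=|\nabla\tau|\,\nu$ on $\partial\Omega$. The derivative of the
area is $\int_{\partial\Omega}|\nabla\tau|=|\Omega|$, so equality must hold in
Lemma \ref{ineq}. Thus $\Omega$ is a disjoint union of discs. There is only one
of them, by \eqref{planar} and additivity.

Now let $n\ge3$ and $2\le m\le n$. Denote by $\nabla_\Pi$ the gradient along
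$\Pi$. By Plancherel's theorem and rotational invariance there is
$\beta=\beta(n,m)>0$ such that
$$
\int\Bigl(\int_{\Omega\cap\Pi}|\nabla_\Pi^mv|^2\Bigr)d\Pi
=\beta\int_\Omega|\nabla^mv|^2=\beta\,T_m(\Omega).
$$
Almost every $\Pi$ is transversal to $\partial\Omega$. Then $\Omega\cap\Pi$ is
empty or smooth, and $v$ restricts to an element of $H^m_0(\Omega\cap\Pi)$. Hence
\begin{equation}\label{chain}
\begin{split}
T_m(\Omega)=\int_\Omega v
&\le\int T_m(\Omega\cap\Pi)^{1/2}
\Bigl(\int_{\Omega\cap\Pi}|\nabla^m_\Pi v|^2\Bigr)^{1/2}d\Pi\\
&\le\Bigl(\int T_m(\Omega\cap\Pi)\,d\Pi\Bigr)^{1/2}
\bigl(\beta\,T_m(\Omega)\bigr)^{1/2},
\end{split}
\end{equation}
where $T_m(\Omega\cap\Pi)$ is computed in the plane $\Pi$. Equality holds exactly
when, on almost every section, $v$ is one and the same positive multiple of the
planar solution to \eqref{eucl}. This is the case for a ball, where $v$ is a
multiple of $(r^2-|x|^2)^m$. By \eqref{chain}, \eqref{planar} and Lemma \ref{sec},
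$$
T_m(\Omega)\le\beta\int T_m(\Omega\cap\Pi)\,d\Pi
\le\beta\int T_m(B\cap\Pi)\,d\Pi=T_m(B).
$$

Suppose that equality holds. Then almost every nonempty section is a disc, by
the planar case. By the equality case of \eqref{chain}, on such a disc
$v=\lambda\,(r_\Pi^2-|x-x_\Pi|^2)^m$, with $\lambda>0$ independent of $\Pi$. It
follows that the Hessian of $(v/\lambda)^{1/m}$ is $-2I$ in $\{v>0\}$, so every
component of this set is a ball. Almost every section of $\{v>0\}$ coincides with
that of $\Omega$, and so is connected. Hence $\{v>0\}$ is a single ball of full
measure in $\Omega$, and $\Omega$ is that ball.
\end{proof}

\end{document}
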